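\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\WN{\mathbb{W}}
\def\W{\mathcal{W}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\oo{\mathfrak{o}}
\def\tO{\widetilde{O}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Limit Theorems for the Empirical $1$-Wasserstein Distance in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a limit theorem for the $1$-Wasserstein distance between the uniform law $P$ on the unit square, or on the flat torus, and its empirical measure $P_n$. We show that $\sqrt{n\log n}\,\{\W_1(P_n,P)-E\W_1(P_n,P)\}$ converges, together with its second moment, to an explicit series of centered chi-square variables. The same holds for two samples. In particular, the length of the optimal matching of Ajtai, Koml\'os and Tusn\'ady has variance of exact order $n/\log n$ and a non-Gaussian limit law. As a consequence we obtain the asymptotic power of the goodness-of-fit test based on $\W_1$ against alternatives at distance $n^{-1/2}$. The proof shows that, although the Euclidean cost is neither smooth nor strictly convex, the randomness at small scales turns it into a quadratic energy at large scales.
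\end{abstract}

\section{Introduction}

To decide whether a sample comes from a given law, or whether two samples share the same law, one needs a distance between probabilities and the distribution of that distance under the null hypothesis. Transport distances are natural candidates, because they take into account the geometry of the sample space. For planar data, the distance from a point pattern to a density is the value of a semidiscrete transport problem, and it has been proposed as a tool for assessing goodness of fit, see \cite{HS}.

This work deals with the original cost of Monge. For probabilities $P,Q$ on a compact metric space $(\Omega,d)$, the $1$-Wasserstein distance and its dual form are
\begin{equation}\label{KR}
\W_1(P,Q)=\min_{\pi}\int d(x,y)\,d\pi(x,y)=\sup_{\operatorname{Lip}(\varphi)\le1}\int\varphi\,d(P-Q),
\end{equation}
where $\pi$ ranges over the couplings of $P$ and $Q$, see \cite{V}. We write $P_n$ and $Q_m$ for the empirical measures of independent i.i.d.\ samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_m$.

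The limit law of the empirical cost is well understood when the potentials in the dual problem form a Donsker class. The rate is then $\sqrt n$ and the limit is the supremum of a Gaussian process. This covers the real line \cite{BGM}, finite spaces \cite{SM}, the semidiscrete problem with a fixed number $N$ of atoms, solved by del Barrio, Gonz\'alez-Sanz and Loubes \cite{BGL}, and other problems of low complexity \cite{HKMS}. In \cite{BGL} the error for $\W_1$ is bounded by a multiple of $\sqrt{N/m}$, which indicates how this theory degenerates when the atoms are as many as the observations. That is the situation of $\W_1(P_n,P)$ for a continuous $P$. A second method, based on the Efron--Stein inequality, gives Gaussian fluctuations around the mean in any dimension \cite{BL}, but with a limit that vanishes when $P=Q$. For $\W_1$ it gives the bound $\Var\W_1(P_n,P)=O(1/n)$. We refer to \cite{BGLR} for a survey.

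In the plane, Ajtai, Koml\'os and Tusn\'ady \cite{AKT} proved in 1984 that the distance between two uniform samples has order $\sqrt{\log n/n}$. For the quadratic cost, the problem linearizes to a Poisson equation \cite{CLPS}, which led to the exact asymptotics of the mean \cite{AST}. The fluctuations of the quadratic cost on the flat torus are the subject of the recent papers of Feng and Mordant \cite{FM} and Feng \cite{F}. For other costs the approximating equation remains nonlinear. The first order asymptotics of the mean were obtained only this year, on the torus and for all power costs, by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}; see also \cite{HWWM}. To our knowledge, neither the limit law nor the order of the variance of $\W_1$ under the null hypothesis was known in the plane.

We determine both. Let $P$ be uniform on the unit square or on the flat torus, let $\lambda_1\le\lambda_2\le\cdots$ be the positive eigenvalues of $-\Delta$ (with Neumann conditions on the square), and set
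\begin{equation}\label{Z}
\cZ=\sum_{k\ge1}\frac{Z_k^2-1}{\lambda_k},\qquad Z_1,Z_2,\dots\ \text{i.i.d.\ standard normal}.
\end{equation}
Theorem~\ref{main} gives the following limits, with a constant $C_*$ determined by an ordinary differential equation.
\begin{itemize}
\item \textbf{One sample.}
$$\sqrt{n\log n}\,\big(\W_1(P_n,P)-E\W_1(P_n,P)\big)\xrightarrow{w}2\pi C_*\cZ.$$
\item \textbf{Two samples} from $P$, of comparable sizes.
$$\sqrt{\frac{nm\log n}{n+m}}\,\big(\W_1(P_n,Q_m)-E\W_1(P_n,Q_m)\big)\xrightarrow{w}2\pi C_*\cZ.$$
\end{itemize}

The difficulty is one of precision. The cost collects contributions from about $\log n$ scales, and its fluctuation is as small as the contribution of one of them. Hence we cannot discard even a few scales in order to separate the small ones from the large ones. We work instead with primal and dual bounds for the effective cost that the small scales assign to a slowly varying flux. In Section~\ref{sec:first} we compute this cost to first order. In Section~\ref{sec:flat}, which contains the main argument, we prove that if it is close to a quadratic function at one scale, then it is much closer to one at a larger scale. After boundedly many such steps the error is smaller than the fluctuation.

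Several ideas come from homogenization: iterative improvement of an approximation \cite{AL}, the use of a small additivity defect to close a duality gap \cite{AS}, and the scale by scale treatment of logarithmically correlated fields \cite{CMOW,ABK}. We also use a scalar form of M\"uller's truncation theorem \cite{Mu}. We prove all the versions that we need. The proofs of the auxiliary lemmas are collected in the Appendix.

\section{Limit theorems for the planar $1$-Wasserstein distance}

\subsection{The transport cost as a functional of a random vector field}

Let $\Omega$ be $[0,1]^2$ or $\T^2=\R^2/\Z^2$. We identify functions on the square with functions on the torus. Integrals are over $\T^2$, and $\|\cdot\|$ is the $L^2$ norm. We treat the two sampling schemes together by setting
$$\xi=\sqrt n\,(P_n-P)\qquad\text{or}\qquad \xi=\sqrt{\tfrac{nm}{n+m}}\,(P_n-Q_m),$$
where $m/n$ stays between two positive constants. Let $\cG_\Omega=\nabla(-\Delta_\Omega)^{-1}$, defined to be zero on constants, and let $\cG=\cG_{\T^2}$. By \eqref{KR}, the normalized distance equals $\cN(\cG_\Omega\xi)$, where
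$$\cN(X)=\sup\Big\{\int\nabla\varphi\cdot X:\ \varphi\text{ is $1$-Lipschitz on }\Omega\Big\}$$
is a seminorm bounded by the $L^1$ norm.

The following parameters are used throughout:
$$\tau=\frac{\log n}{8\pi},\qquad \ell=(\log\tau)^2,\qquad \mu=\tau^{-16},\qquad \nu=e^{-\ell},\qquad K(s)=e^{4\pi s}.$$
All statements are for large $n$, and constants $C$ do not depend on $n$. A quantity is \emph{moderate} if it is $O(\tau^C)$ for some $C$. It is \emph{negligible}, and is denoted by $\oo$, if it is $O(\tau^{-C})$ for every $C$. For functions of $a\in\R^2$, both notions allow an extra factor $1+|a|^2$. We write $\tO(x)$ for a term bounded in absolute value by $C\ell^Cx$.

Let $\Pi_s$ be the projection on the Fourier modes $k\in\Z^2$ with $|k|\le K(s)$. We call $s$ the \emph{depth}; the spacing of the sample corresponds to depth $\tau$. Among the fields of $L^2(\T^2;\R^2)$ annihilated by $\Pi_s$, let $\cS_s$ be the space of gradients and $\cB_s$ the space of divergence free fields. Given a white noise $\WN$ on $\T^2$, put
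$$\cF_s=\sigma(\Pi_s\WN),\qquad\Gamma_s=\Pi_s\cG\WN,\qquad\Gamma_{s,s'}=\Gamma_{s'}-\Gamma_s .$$
Comparing a lattice sum with an integral shows that $\Gamma_{s,s'}(x)$ is a centered Gaussian vector with covariance $(s'-s+O(1/K(s)))I$. We only use increments with $s\ge\tau^{1/3}$ and $s'-s\ge1$. In expectations of moderate functions we may therefore take this covariance to be $(s'-s)I$, at a negligible cost. Likewise, we may ignore the event that a centered Gaussian vector exceeds a fixed multiple of $\ell$ times its standard deviation. We denote by $H_t$ the convolution with the law $N(0,tI)$ on $\R^2$.

The first lemma replaces the large scales of the sample by Gaussian ones and keeps the small scales. Let $s_*=\tau-2\ell$, let $1/\rho$ be the power of two in $[K(\tau-\ell),2K(\tau-\ell))$, and let $\cA$ be the operator that averages over the cells of the grid $\rho\Z^2$.

\begin{Lemma}\label{coupling}
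The samples, a white noise $\WN$ and a field $G=\Gamma_{s_*}+G_*$ can be constructed on one probability space with the following properties.
\begin{enumerate}[(i)]
\item The field $G_*\in\cS_{s_*}$ is independent of $\cF_{s_*}$ and $E\|G_*\|^2\le C\ell$. Its law is invariant under translations by $\rho\Z^2$ and under the rotation by $\pi/2$.
\item If $s\le\tau/2$ and $\Psi:L^2\to\R$ is $1$-Lipschitz, possibly depending on $\Pi_s\WN$, then $\Var(\Psi(G)\mid\cF_s)\le CK(s)^{-2}$.
\item $E\|\cG\xi-G\|_{L^1}^2\le C\tau^{-4}$. Moreover, $E|\xi(\varphi)-\WN(\varphi)|^2\le C\nu\|\varphi\|^2+C\|\varphi-\cA\varphi\|^2$ whenever $\int\varphi=0$.
\end{enumerate}
\end{Lemma}

We write $G^s=G-\Gamma_s$ for $s\le s_*$. This field is independent of $\cF_s$. The square will be reduced to the torus through the operator $\cJ=\cG_\Omega-\cG$, which vanishes when $\Omega=\T^2$.

\begin{Lemma}\label{square}
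On the square, the kernel of $\cJ$ satisfies $\int|J(x,y)|^2dy\le C\log(2/\operatorname{dist}(x,\partial\Omega))$. In Hilbert--Schmidt norm,
$$\|(I-\Pi_s)\cJ\|_{HS}+\|\cJ(I-\Pi_s)\|_{HS}\le CK(s)^{-1/30},\qquad\|\cJ(I-\cA)\|_{HS}\le C\rho^{1/30}.$$
\end{Lemma}

To work in $L^2$ with unique minimizers, we replace the cost $|j|$ of a flux and the constraint $|\nabla\varphi|\le1$ by
$$f(j)=|j|+\nu|j|^2,\qquad g(y)=\frac\mu2|y|^2+\frac1{2\mu}(|y|-1)_+^2 .$$
The function $g$ is $\mu$-strongly convex and $\nabla g$ is $2/\mu$-Lipschitz. The next lemma restores the constraint.

\begin{Lemma}\label{trunc}
Let $|\zeta|\le1$ and let $\sigma\in L^2$ be a gradient on $\T^2$. There is a gradient $\sigma'$ on $\T^2$ with $|\zeta+\sigma'|\le1+C\tau^{-3}$ and
$$\int\big(\sigma\cdot X-g(\zeta+\sigma)\big)\le\int\sigma'\cdot X+C\tau^{-4}\|X\|^2\qquad\text{for all }X\in L^2 .$$
With $\zeta=0$, the same holds for gradients on the square.
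\end{Lemma}

The last lemma defines the constant in our results.

\begin{Lemma}\label{profile}
There is a unique continuous radial concave function $u$ on the closed unit disc, smooth and positive inside and zero on the circle, such that
$$\det(-D^2u)=4/u^2 .$$
It satisfies $|\nabla u|\le Cu^{-1/3}$, $|D^2u|\le Cu^{-5/3}$, $|D^3u|\le Cu^{-3}$ and $|(D^2u)^{-1}|\le Cu^{1/3}$. The function $\Lambda(a)=\max_{|\zeta|\le1}\{a\cdot\zeta+u(\zeta)\}$ is smooth and $1$-Lipschitz, with bounded third derivatives, and $D^2\Lambda(a)=(-D^2u(\zeta))^{-1}$ at the maximizer $\zeta$.
\end{Lemma}

We set $\omega=u(0)$ and $C_*=\omega/\sqrt{8\pi}$.

\subsection{Main results: limit theorems under the null hypothesis}

The series \eqref{Z} converges in $L^2$ and has variance $2\sum_k\lambda_k^{-2}$. It is not Gaussian, since its third cumulant is $8\sum_k\lambda_k^{-3}$.

\begin{Theorem}\label{main}
Let the observations have the uniform law $P$ on $\Omega=[0,1]^2$ or $\Omega=\T^2$.
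\begin{itemize}
\item \textbf{(One sample case)} As $n\to\infty$,
$$\sqrt{n\log n}\,\big(\W_1(P_n,P)-E\W_1(P_n,P)\big)\xrightarrow{w}2\pi C_*\cZ.$$
\item \textbf{(Two sample case)} If $n,m\to\infty$ and $m/(n+m)$ has a limit in $(0,1)$, then
$$\sqrt{\frac{nm\log n}{n+m}}\,\big(\W_1(P_n,Q_m)-E\W_1(P_n,Q_m)\big)\xrightarrow{w}2\pi C_*\cZ.$$
\end{itemize}
In both cases the second moments converge. Moreover, $\sqrt n\,E\W_1(P_n,P)$ and $\sqrt{nm/(n+m)}\,E\W_1(P_n,Q_m)$ are equivalent to $C_*\sqrt{\log n}$.
\end{Theorem}

The last assertion identifies $C_*$ with the first order constant, whose existence on the torus is due to \cite{AGGT}. This constant disappears from the relative fluctuations, as the case $m=n$ shows.

\begin{Corollary}
Let $L_n=\min_\pi\sum_{i=1}^nd(X_i,Y_{\pi(i)})$, where $\pi$ ranges over the permutations of $\{1,\dots,n\}$. Then
$$\log n\,\Big(\frac{L_n}{EL_n}-1\Big)\xrightarrow{w}2\pi\cZ\qquad\text{and}\qquad\Var L_n\sim2\pi\omega^2\Big(\sum_{k\ge1}\lambda_k^{-2}\Big)\frac n{\log n}.$$
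\end{Corollary}

The test based on $\W_1$ also detects alternatives at distance $n^{-1/2}$, although they are much closer to $P$ than $P_n$ is. Let $e_k$ be real orthonormal eigenfunctions associated with the $\lambda_k$.

\begin{Corollary}\label{power}
Let the $X_i$ have density $1+q/\sqrt n$, with $q$ bounded and $\int q=0$, and let $E_0$ denote expectation under $q=0$. Then
$$\sqrt{n\log n}\,\big(\W_1(P_n,P)-E_0\W_1(P_n,P)\big)\xrightarrow{w}2\pi C_*\sum_{k\ge1}\frac{(Z_k+\int qe_k)^2-1}{\lambda_k}.$$
\end{Corollary}

\subsection{Proof of Theorem~\ref{main}}

We first formalize the effective cost. Put
$$R_s(v)=\nu(1+\|v\|^2)+\nu^{-2}\|v-\Pi_sv\|^2 .$$
Moderate functions $U,D:\R^2\to\R$ are called, respectively, a \emph{primal bound} and a \emph{dual bound at depth $s$} if, for every deterministic $v\in L^2(\T^2;\R^2)$,
\begin{align}
E\min_{B\in\cB_s}\int f(v+G^s+B)&\le\int U(v)+R_s(v),\label{Pb}\\
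E\min_{\sigma\in\cS_s}\int\big(g(v+\sigma)-\sigma\cdot G^s\big)&\le\int D(v)+R_s(v).\label{Db}
\end{align}
By independence, these inequalities apply conditionally on $\cF_s$ to any $\cF_s$-measurable field $v$.

A depth $T=T(n)$ is \emph{flat} if there are bounds $U,D$ at depth $T$, and numbers $c\sim\omega\sqrt\tau$ and $\kappa\sim\omega/(2\sqrt\tau)$, such that for $|a|\le\ell\sqrt T$
\begin{equation}\label{flat}
U(a)\le c+\frac\kappa2|a|^2+\kappa\,\tO(T^2/\tau),\qquad D(\kappa a)\le-c+\frac\kappa2|a|^2+\kappa\,\tO(T^2/\tau).
\end{equation}
Sections~\ref{sec:first} and~\ref{sec:flat} prove the following result.

\begin{Proposition}\label{key}
There is a flat depth $T$ with $\tau^{0.4}\le T\le\tau^{0.45}$.
\end{Proposition}

Take this $T$, and set
$$v=\cG_\Omega\Pi_T\WN=\Gamma_T+\cJ\Pi_T\WN,\qquad X=v+G^T .$$
In the rest of this subsection, errors are measured in quadratic mean. By Lemmas~\ref{coupling}(iii) and~\ref{square}, $\|\cJ\xi-\cJ\Pi_T\WN\|$ is negligible. Together with Lemma~\ref{coupling}(ii) and (iii), this gives
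\begin{equation}\label{reduce}
\cN(\cG_\Omega\xi)=\cN(X)+O(\tau^{-2})=E[\cN(X)\mid\cF_T]+O(\tau^{-2}).
\end{equation}
The field $v$ is Gaussian. By Lemma~\ref{square}, $\|v-\Pi_Tv\|$ is $O(K(T)^{-1/30})$ in every $L^p$, so $R_T(v)$ is negligible. The same lemma gives $E|v(x)|^2\le CT$ outside a set of measure $O(e^{-T})$, on which it grows only logarithmically. Hence \eqref{flat} may be used at every point in the integrals $\int U(v)$ and $\int D(\kappa v)$, with a negligible error.

\emph{Upper bound.} Let $B=\nabla^\perp\psi$, with $\int\psi=0$, be the minimizer in \eqref{Pb}. Then $\|B\|\le C\nu^{-1/2}(1+\|X\|)$ and $\|\psi\|\le\|B\|/K(T)$. On the torus $\cN(B)=0$. On the square, let $\chi$ be a cutoff equal to one near $\partial\Omega$ and supported within distance $1/K(T)$ of it. The field $\nabla^\perp((1-\chi)\psi)$ is orthogonal to all gradients on $\Omega$, so
$$\cN(B)\le\|\nabla(\chi\psi)\|_{L^1}\le CK(T)^{-1/2}\|B\|,$$
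which is negligible. Since $\cN(X)\le\int f(X+B)+\cN(B)$, we get
$$E[\cN(X)\mid\cF_T]\le\int U(v)+\oo\le c+\frac\kappa2\|v\|^2+\kappa\,\tO(T^2/\tau).$$

\emph{Lower bound.} Let $\sigma$ be the minimizer in \eqref{Db} for the field $\kappa v$. Its norm is moderate, by strong convexity. As $\kappa v+\sigma$ is a gradient on $\Omega$, Lemma~\ref{trunc} gives
$$\cN(X)\ge\int\big((\kappa v+\sigma)\cdot(v+G^T)-g(\kappa v+\sigma)\big)-C\tau^{-3}\|X\|-C\tau^{-4}\|X\|^2 .$$
The terms $\int v\cdot G^T$ and $\int v\cdot\sigma$ involve only $v-\Pi_Tv$ and are negligible. Therefore
$$E[\cN(X)\mid\cF_T]\ge\kappa\|v\|^2-\int D(\kappa v)-O(\tau^{-2})\ge c+\frac\kappa2\|v\|^2-\kappa\,\tO(T^2/\tau).$$

Since $T^2/\tau\le\tau^{-0.1}$, the two bounds and \eqref{reduce} yield
\begin{equation}\label{expansion}
\cN(\cG_\Omega\xi)=c+\frac\kappa2\|v\|^2+o(\kappa).
\end{equation}
Now $\|v\|^2$ is the quadratic form in $\WN$ given by the operator $\Pi_T(-\Delta_\Omega)^{-1}\Pi_T$, which converges to $(-\Delta_\Omega)^{-1}$ in Hilbert--Schmidt norm. Thus $\|v\|^2-E\|v\|^2=\cZ+o(1)$, with $Z_k=\WN(e_k)$. Finally,
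$$\frac\kappa2\sim\frac{2\pi C_*}{\sqrt{\log n}},\qquad c\sim C_*\sqrt{\log n},\qquad\kappa E\|v\|^2\le C\kappa T=o(1).$$
This proves Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{power}]
Under the null hypothesis the log-likelihood ratio is $\xi(q)-\|q\|^2/2+o_P(1)$. By Lemma~\ref{coupling}(iii) and \eqref{expansion}, it converges jointly with the statistic to $(\WN(q)-\|q\|^2/2,\,2\pi C_*\cZ)$. Le Cam's third lemma and the Cameron--Martin formula replace $\WN$ by $\WN+q$ in the limit.
\end{proof}

\section{First order bounds for the effective cost}\label{sec:first}

\subsection{Cell problems}

For $\tau^{1/3}\le s\le s_*-\ell$ and $0\le\kappa\le1$, define
\begin{align}
U_s(a)&=E\min\Big\{\int f(a+G^s+B):\ B\in\cB_{s+\ell}\Big\},\label{Us}\\
D_{s,\kappa}(\zeta)&=E\min\Big\{\int\big(g(\zeta+\sigma)-\sigma\cdot G^s\big):\ \sigma\in\kappa\Gamma_{s,s+\ell}+\cS_{s+\ell}\Big\}.\label{Ds}
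\end{align}
Between the depths $s$ and $s+\ell$ the noise is kept, but the response to it is prescribed and does not depend on $a$ or $\zeta$. This allows us to glue minimizers with a negligible loss.

\begin{Lemma}\label{patch}
The functions $U_s$ and $D_{s,\kappa}$ are a primal and a dual bound at depth $s$. They are invariant under the rotation by $\pi/2$.
\end{Lemma}

Bounds can be moved to smaller depths. Let $U,D$ be bounds at depth $s+h$, with $h\ge\ell$. Apply \eqref{Pb} to $v+\Gamma_{s,s+h}$. Apply \eqref{Db} to $v+\kappa\Gamma_{s,s+h}$, and add $\kappa\Gamma_{s,s+h}$ to the minimizer. Since $E\|\Gamma_{s,s+h}\|^2=2h+\oo$, we find that
\begin{equation}\label{move}
H_hU+\oo\quad\text{and}\quad H_{\kappa^2h}D-2\kappa h+\oo\quad\text{are bounds at depth }s.
\end{equation}
For constant $v$ these competitors are admissible in \eqref{Us} and \eqref{Ds}, so
\begin{equation}\label{sub}
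U_s\le H_hU+\oo,\qquad D_{s,\kappa}\le H_{\kappa^2h}D-2\kappa h+\oo.
\end{equation}
We also have a weak duality inequality. If $B$ is the minimizer in \eqref{Us} and $\sigma'$ is a gradient, then $\int\sigma'\cdot G^s=\int(\zeta+\sigma')\cdot(a+G^s+B)-a\cdot\zeta$. Applying Lemma~\ref{trunc} to the minimizer in \eqref{Ds}, we obtain
\begin{equation}\label{weak}
U_s(a)+D_{s,\kappa}(\zeta)\ge a\cdot\zeta-C\tau^{-2}\qquad\text{for }|a|\le\tau,\ |\zeta|\le1 .
\end{equation}

\subsection{Comparison with the self-similar profile}

Let $\Lambda_t(a)=\sqrt t\,\Lambda(a/\sqrt t)=\max_{|\zeta|\le1}\{a\cdot\zeta+\sqrt t\,u(\zeta)\}$. By Lemma~\ref{profile}, it solves $\partial_t\Lambda_t=\sqrt{\det D^2\Lambda_t}$ with initial value $|a|$.

\begin{Proposition}\label{first}
For $\tau^{1/3}\le s\le\tau/2$, $t=\tau-s$, $a\in\R^2$ and $|\zeta|\le1$,
\begin{equation}\label{barrier}
U_s(a)\le\Lambda_t(a)+\mathcal E+\nu'|a|^2,\qquad D_{s,0}(\zeta)\le-\sqrt t\,u(\zeta)+\mathcal E,
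\end{equation}
with $\mathcal E\le C\tau^{1/2-1/300}$ and $\nu'\le\tau\nu$. In particular, the depth $T_0=\tau^{1-1/600}$ is flat.
\end{Proposition}

\begin{proof}
Put $\theta=\tau^{-1/100}$ and $h=\theta^{20}\tau$. If $t\in[\theta\tau,2\theta\tau]$, the competitors $B=0$ and $\sigma=0$ give \eqref{barrier} with $\mathcal E=C\sqrt{\theta\tau}$ and $\nu'=\nu$. Suppose that \eqref{barrier} holds at some depth $s$ with $t\ge\theta\tau$ and $\mathcal E\ge\sqrt{\theta\tau}$. We claim that it then holds at depth $s-h-\ell$ with
$$\mathcal E+C\theta^{1/3}h/\sqrt t\qquad\text{and}\qquad\nu'+\nu .$$
There are at most $\tau^{1/5}$ steps, and the sum of $h/\sqrt t$ over them is $O(\sqrt\tau)$. So the claim proves \eqref{barrier}.

For a positive definite matrix $A$ with $|A|\le C$ and $|A^{-1}|\le C\theta^{-2}$, define Gaussian fields by
$$\widehat Z(k)=\frac{|k|^2}{k\cdot A^{-1}k}\,\widehat\Gamma_{s-h,s}(k),\qquad Y=A^{-1}Z .$$
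Then $Z\in\cS_{s-h}$ and $Y-\Gamma_{s-h,s}\in\cB_{s-h}$. At each point, $E|Z|^2\le Ch$ and $E|Y|^2\le C\theta^{-4}h$. The mean of $1/(e\cdot A^{-1}e)$ over the unit circle is $\sqrt{\det A}$, and hence
\begin{equation}\label{response}
E[Y\cdot AY]=E[Z\cdot A^{-1}Z]=E[Z\cdot\Gamma_{s-h,s}]=2h\sqrt{\det A}+\oo .
\end{equation}

\emph{Primal step.} Apply the bound $U_s$ to $a+\Gamma_{s-h-\ell,s-h}+Y$. Since $\Lambda_t$ is $1$-Lipschitz,
$$U_{s-h-\ell}(a)\le E\Lambda_t(a+Y(0))+C\sqrt\ell+\mathcal E+(\nu'+\nu)|a|^2 .$$
Let $\zeta$ be the maximizer that defines $\Lambda_t(a)$. If $u(\zeta)\ge\theta$, take $A=(-D^2u(\zeta))^{-1}$. Then $D^2\Lambda_t(a)=A/\sqrt t$ and $\sqrt{\det A}=u(\zeta)/2$. Taylor's formula and \eqref{response} give
$$E\Lambda_t(a+Y(0))\le\Lambda_t(a)+\frac{hu(\zeta)}{2\sqrt t}+C\theta^{-6}\frac{h^{3/2}}t\le\Lambda_{t+h+\ell}(a)+C\theta\frac h{\sqrt t}.$$
For the second inequality we used $\Lambda_{t+h+\ell}(a)\ge\Lambda_t(a)+(\sqrt{t+h}-\sqrt t)u(\zeta)$ and $h/t\le\theta^{19}$. If $u(\zeta)<\theta$, take $A=I$. Now $|D^2\Lambda_t(a)|\le C\theta^{1/3}/\sqrt t$, so $E\Lambda_t(a+Y(0))\le\Lambda_t(a)+C\theta^{1/3}h/\sqrt t$. This suffices, because $\Lambda_t$ increases with $t$. In both cases $\sqrt\ell\le\theta h/\sqrt t$.

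\emph{Dual step.} If $u(\zeta)<\theta$, the trivial bound $D_{s-h-\ell,0}(\zeta)\le\mu$ is enough. Otherwise take $A=(-D^2u(\zeta))^{-1}$, and apply the bound $D_{s,0}$ to $\zeta+Z/\sqrt t$. By \eqref{response},
$$D_{s-h-\ell,0}(\zeta)\le ED_{s,0}\big(\zeta+Z(0)/\sqrt t\big)-hu(\zeta)/\sqrt t+\oo .$$
On the ball of radius $\theta^2$ around $\zeta$ we have $u\ge\theta/2$ and $|D^3u|\le C\theta^{-3}$. The vector $\zeta+Z(0)/\sqrt t$ leaves this ball with negligible probability. By \eqref{barrier} and Taylor's formula, the right side is therefore at most
$$-\sqrt t\,u(\zeta)-\frac{hu(\zeta)}{2\sqrt t}+\mathcal E+C\theta^{-3}\frac{h^{3/2}}t\le-\sqrt{t+h+\ell}\,u(\zeta)+\mathcal E+C\theta\frac h{\sqrt t}.$$
This proves the claim.

For the last assertion, the equation for $u$ and radial symmetry give
$$u(\zeta)=\omega-|\zeta|^2/\omega+O(|\zeta|^4),\qquad\Lambda(a)=\omega+\omega|a|^2/4+O(|a|^4)$$
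near the origin. Take $t=\tau-T_0$, $c=\omega\sqrt t$ and $\kappa=\omega/(2\sqrt t)$. Then \eqref{barrier} implies \eqref{flat}, since $\kappa T_0^2/\tau$ has order $\tau^{1/2-1/300}$.
\end{proof}

\section{A quadratic expansion of the effective cost}\label{sec:flat}

At depth $T_0$ the error in \eqref{flat} still exceeds the size $\kappa$ of the fluctuations by a factor close to $\tau$. We now show that this error improves by itself.

\begin{Proposition}\label{improve}
Let $T$ be a flat depth with $\tau^{0.45}\le T\le T_0$, and let $\varepsilon=T/\tau$. Then $T_1=\varepsilon^{1/16}T$ is flat.
\end{Proposition}

Proposition~\ref{key} follows. Indeed, starting from $T_0$, each application divides the depth by at least $\tau^{1/9600}$. After a fixed number of steps the depth falls below $\tau^{0.45}$, and at that moment it is at least $\tau^{0.45-0.55/16}\ge\tau^{0.4}$.

\begin{proof}
Let $U,D,c,\kappa$ be as in \eqref{flat}, and set
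$$M=\varepsilon^{3/4}T,\qquad\delta=\varepsilon^{1/8},\qquad c_s=c+\kappa(T-s).$$
The error at depth $T$ is $\kappa\,\tO(\varepsilon T)$, and we must reach $\kappa\,\tO(\delta\varepsilon T)$ at depth $T_1$. Note that $M\ge\tau^{0.03}$ and $\kappa\delta\varepsilon T\ge\tau^{-1}$. For $s\in[T/4,T/2]$, define $V_s$ by
\begin{equation}\label{V}
D_{s,\kappa}(\kappa a)=-c_s+\frac\kappa2|a|^2+\kappa V_s(a).
\end{equation}
The plan is to find one depth $s$ at which $U_s(a)$ is at most $c_s+\frac\kappa2|a|^2-\kappa V_s(a)$, up to the improved error. The remaining scales then smooth $V_s$.

\medskip
\emph{Step 1: a band of depths where optimizing gains little.}
By \eqref{sub} and \eqref{flat}, on the ball $|a|\le\frac34\ell\sqrt T$ we have $V_s(a)\le\tO(\varepsilon T)$ and $U_s(a)\le c_s+\frac\kappa2|a|^2+\kappa\,\tO(\varepsilon T)$. The second inequality and \eqref{weak} bound $V_s$ from below. Thus
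\begin{equation}\label{Vsize}
V_s(a)=\tO(\varepsilon T)\qquad\text{for }|a|\le\tfrac34\ell\sqrt T .
\end{equation}
Applying \eqref{sub} to the bound $D_{s+M,\kappa}$ gives $V_s\le H_MV_{s+M}+\oo$.

Consider the depths $s_i=T/4+iM\le T/2$. The numbers $H_{s_i+T}V_{s_i}(0)$ are $\tO(\varepsilon T)$, and their increments are $H_{s_i+T}(H_MV_{s_{i+1}}-V_{s_i})(0)$. There are of order $T/M$ increments, so one of them is at most $\tO(\varepsilon M)$. We fix the corresponding depth $s$. Then
\begin{equation}\label{defect}
\eta:=|H_MV_{s+M}-V_s|\qquad\text{satisfies}\qquad H_{s+T}\eta(0)=\tO(\varepsilon M).
\end{equation}

In Steps 2 to 4 we fix $a$ with $|a|\le\frac14\ell\sqrt T$, and write
$$s'=s+2\ell,\qquad A=a+\Gamma_{s,s'} .$$

\medskip
\emph{Step 2: a flux that is admissible up to a residual.}
Let $\sigma$ be the minimizer in \eqref{Ds} for $\zeta=\kappa a$, and let $j=\nabla g(\kappa a+\sigma)$. The second moments of $\|\sigma\|$ and $\|j\|$ are moderate. The optimality condition says that $j-G^s$ is orthogonal to $\cS_{s+\ell}$.

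Let $\Theta$ be a smooth radial Fourier multiplier, equal to one for $|k|\le K(s+\ell)$ and to zero for $|k|\ge2K(s+\ell)$. Its kernel has $L^1$ norm at most a constant $C_0\ge1$. Put
$$r=\Theta(j-G^s-a),\qquad B_0=(I-\Theta)(j-G^s-a).$$
Then $B_0\in\cB_{s+\ell}$, the residual $r$ is orthogonal to $\cS_{s+\ell}$, and
\begin{equation}\label{decomp}
j=a+G^s+B_0+r .
\end{equation}
Since $g$ is convex and equals $\mu/2$ on the unit circle, $|j|\le j\cdot(\kappa a+\sigma)-g(\kappa a+\sigma)+\mu$. Also $\int r\cdot(\kappa a+\sigma)=\kappa\int r\cdot A$, because $\kappa a+\sigma-\kappa A\in\cS_{s+\ell}$. Inserting \eqref{decomp} and using \eqref{V}, we obtain
\begin{equation}\label{costj}
E\int|j|\le c_s+\frac\kappa2|a|^2-\kappa V_s(a)+\kappa E\int r\cdot A+\mu .
\end{equation}

Given $\cF_{s'}$, the map $G\mapsto\sigma$ is $\mu^{-1}$-Lipschitz, by strong convexity. So $G\mapsto r$ is $C\mu^{-2}$-Lipschitz. The field $r$ lies in a space of dimension $O(K(s+\ell)^2)$. Applying Lemma~\ref{coupling}(ii) to each coordinate, we see that $\bar r=E[r\mid\cF_{s'}]$ satisfies
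\begin{equation}\label{conc}
E\|r-\bar r\|^2\le C\mu^{-4}K(s+\ell)^2/K(s')^2=\oo .
\end{equation}

\medskip
\emph{Step 3: the residual is small.}
Let $w_0$ be an $\cF_{s'}$-measurable field with $|w_0|\le\sqrt T$, and let $w=\Theta w_0$. Apply the dual bound $D_{s+M,\kappa}$ to $\kappa(a+\Gamma_{s,s+M}+w)$. Let $\tilde\sigma$ be the sum of $\kappa\Gamma_{s,s+M}$ and the minimizer in \eqref{Db}. We expand the square in \eqref{V} and integrate out $\Gamma_{s',s+M}$, which is independent of $\cF_{s'}$. With $\bar V=H_{M-2\ell}V_{s+M}$, this gives
$$E\int\big(g(\kappa a+\tilde\sigma+\kappa w)-\tilde\sigma\cdot G^s\big)\le-c_s+\frac\kappa2|a|^2+\kappa E\int\Big(A\cdot w+\frac{|w|^2}2+\bar V(A+w)\Big)+\oo .$$
On the other hand $\tilde\sigma-\sigma\in\cS_{s+\ell}$. By convexity of $g$ and the optimality condition, the left side is at least $D_{s,\kappa}(\kappa a)+\kappa E\int j\cdot w$. Since $\Theta$ is self-adjoint and $\Pi_{s'}w=w$, we have $\int j\cdot w=\int A\cdot w+\int r\cdot w_0$. Therefore
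$$E\int\bar r\cdot w_0\le E\int\Big(\frac{|w|^2}2+\bar V(A+w)\Big)-V_s(a)+\oo .$$

Here the Gaussian smoothing over the band enters. By \eqref{Vsize}, on the ball of radius $\frac12\ell\sqrt T$ the function $\bar V$ is Lipschitz with constant $b=\tO(\varepsilon T/\sqrt M)$. Moreover $E\bar V(A(x))=H_MV_{s+M}(a)+\oo$. It follows that
$$E\int\bar r\cdot w_0\le\eta(a)+E\int\Big(\frac{C_0^2}2|w_0|^2+C_0b|w_0|\Big)+\oo .$$
Let $y=(|\bar r|-C_0b)_+$. Choose $w_0$ in the direction of $\bar r$, with length $\min(y/C_0^2,\sqrt T)$. We conclude that
\begin{equation}\label{huber}
E\int\min(y^2,\sqrt T\,y)\le C\eta(a)+\oo .
\end{equation}

Let $r_1(x)$ be the projection of $\bar r(x)$ on the disc of radius $\delta\sqrt T$, and let $r_2=r-r_1$. Since $b=\tO(\varepsilon^{5/8}\sqrt T)$, we have $C_0b\le\delta\sqrt T/2$. So $|r_1|\le C_0b+\min(y,\sqrt T)$ and $|\bar r-r_1|\le y\mathbf 1_{\{y\ge\delta\sqrt T/2\}}$. From \eqref{conc} and \eqref{huber},
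\begin{equation}\label{split}
E\|r_1\|^2\le C(b^2+\eta(a))+\oo,\qquad E\|r_2\|_{L^1}\le\frac{C\eta(a)}{\delta\sqrt T}+\oo .
\end{equation}

\medskip
\emph{Step 4: removing the residual.}
The part $r_2$ can be removed at the price of its $L^1$ norm. This would be too expensive for $r_1$, which we cancel by mixing $j$ with a small proportion of another flux. Apply the primal bound $U$, at depth $T$, to
$$v=a+\Gamma_{s,T}-\frac{1-\delta}\delta\,r_1 .$$
The last term is bounded by $\sqrt T$. Also
$$\|v-\Pi_Tv\|\le\frac{\|\nabla r_1\|}{\delta K(T)}\le\frac{\|\nabla\bar r\|}{\delta K(T)}\le e^{-T}\|\bar r\|,$$
so $ER_T(v)$ is negligible. We obtain $B_1\in\cB_T$ such that $j_1=v+G^T+B_1$ satisfies
\begin{equation}\label{costj1}
E\int f(j_1)\le c_s+\frac\kappa2|a|^2-\kappa\frac{1-\delta}\delta E\int r_1\cdot A+\frac\kappa{\delta^2}E\|r_1\|^2+\kappa\,\tO(\varepsilon T).
\end{equation}
We used \eqref{flat} and the independence of $r_1$ and $\Gamma_{s',T}$. By \eqref{decomp},
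$$(1-\delta)(j-r_2)+\delta j_1=a+G^s+(1-\delta)B_0+\delta B_1,$$
which is admissible in \eqref{Us}. As $f$ is convex and $\nu E\|j-r_2\|^2=\oo$,
$$U_s(a)\le(1-\delta)E\int|j|+E\|r_2\|_{L^1}+\delta E\int f(j_1)+\oo .$$

Insert \eqref{costj} and \eqref{costj1}. The linear terms add up to $(1-\delta)\kappa E\int r_2\cdot A$. This is at most $E\|r_2\|_{L^1}+\oo$, because $\kappa|A(x)|\le1$ outside an event of negligible probability. Now use \eqref{Vsize} and \eqref{split}, together with $b^2/\delta=\tO(\delta\varepsilon T)$ and $1/\sqrt T\le C\kappa/\sqrt\varepsilon$. We arrive at
\begin{equation}\label{gap}
U_s(a)\le c_s+\frac\kappa2|a|^2-\kappa V_s(a)+\kappa\,\tO(\delta\varepsilon T)+\frac{C\kappa\,\eta(a)}{\delta\sqrt\varepsilon}\qquad\text{for }|a|\le\tfrac14\ell\sqrt T .
\end{equation}

\medskip
\emph{Step 5: smoothing.}
Let $U'$ and $D'$ be the bounds at depth $T_1$ that \eqref{move} produces from $U_s$ and $D_{s,\kappa}$, and let $\tilde V=H_{s-T_1}V_s$. For $|a|\le\sqrt T$, the density of $N(a,(s-T_1)I)$ is at most a constant times that of $N(0,(s+T)I)$. By \eqref{defect},
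$$\frac{H_{s-T_1}\eta(a)}{\delta\sqrt\varepsilon}=\tO\Big(\frac{\varepsilon M}{\delta\sqrt\varepsilon}\Big)=\tO(\delta\varepsilon T).$$
Hence \eqref{gap} and \eqref{V} give, for $|a|\le\sqrt T$,
\begin{align*}
U'(a)&\le c_{T_1}+\frac\kappa2|a|^2-\kappa\tilde V(a)+\kappa\,\tO(\delta\varepsilon T),\\
D'(\kappa a)&\le-c_{T_1}+\frac\kappa2|a|^2+\kappa\tilde V(a)+\oo .
\end{align*}
On this ball, the derivatives of $\tilde V$ of order $i\le4$ are $\tO(\varepsilon T^{1-i/2})$, by \eqref{Vsize}. Since $\tilde V$ is invariant under the rotation by $\pi/2$, its odd derivatives vanish at the origin and $D^2\tilde V(0)=\vartheta I$, with $\vartheta=\tO(\varepsilon)$. As $\varepsilon T_1^2/T=\delta\varepsilon T$, Taylor's formula gives
$$\tilde V(a)=\tilde V(0)+\frac\vartheta2|a|^2+\tO(\delta\varepsilon T)\qquad\text{for }|a|\le2\ell\sqrt{T_1}.$$
Set $c'=c_{T_1}-\kappa\tilde V(0)$ and $\kappa'=(1-\vartheta)\kappa$, so that $c'\sim c$ and $\kappa'\sim\kappa$. The first inequality in \eqref{flat} holds for $U',c',\kappa',T_1$. For the second one, evaluate the bound for $D'$ at $(1-\vartheta)a$ and note that $\kappa(1+\vartheta)(1-\vartheta)^2\le\kappa'$. Thus $T_1$ is flat.
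\end{proof}

We close with some comments on the scope of the results.
\begin{enumerate}
\item We do not determine the mean to the precision $(n\log n)^{-1/2}$, so Theorem~\ref{main} does not allow one to replace it by $C_*\sqrt{\log n/n}$. For a test of uniformity the mean depends only on the sample sizes and can be simulated.
\item The expansion \eqref{expansion} shows that the test based on $\W_1$ is asymptotically equivalent to a quadratic test of Cram\'er--von Mises type. The errors in the proof decay only as small powers of $\log n$, and we make no claim about accuracy for moderate $n$.
\item Translation invariance is used in Lemma~\ref{patch}. The dimension is used through the fact that all scales contribute equally to the variance of $\Gamma_s(x)$. Nonuniform densities and higher dimensions are not treated here.
\end{enumerate}

\section{Appendix}

\subsection{Proofs of Lemmas}

\begin{proof}[Proof of Lemma~\ref{coupling}]
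It is enough to treat one sample. For two samples, perform independent constructions with the same scale parameters, and combine them with the coefficients $\sqrt{m/(n+m)}$ and $-\sqrt{n/(n+m)}$.

The mean number of points in a cell is $\bar N=n\rho^2$, which has order $e^{8\pi\ell}$. By \cite{Rio}, the quadratic Wasserstein distance between a standardized Poisson law of mean $\bar N$ and the standard normal law is $O(\bar N^{-1/2})$. So for each cell $q$ the quantile transform of $\WN(q)$ is a Poisson variable $N'_q$ with
$$E\big|(N'_q-\bar N)/\sqrt{\bar N}-\WN(q)/\rho\big|^2\le C/\bar N .$$
List the corresponding $N'=\sum_qN_q'$ cell labels in uniformly random order. Given $N'$, they are i.i.d.\ and uniform. Truncate this list, or extend it by independent uniform labels, to length $n$, and call $N_q$ the resulting multinomial counts. Independently, take i.i.d.\ uniform points $X_{q,1},X_{q,2},\dots$ in each cell. The first $N_q$ points of each cell form the sample.

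Let $P_q$ be the uniform law on $q$, and define
$$\xi_0=n^{-1/2}\sum_q\sum_{i\le\bar N}(\delta_{X_{q,i}}-P_q),\qquad\xi_1=\xi-\xi_0-\cA\WN .$$
For $\int\varphi=0$ we have
\begin{equation}\label{cov}
E\xi_0(\varphi)^2\le\|\varphi-\cA\varphi\|^2,\qquad E\xi_1(\varphi)^2\le C\bar N^{-1/2}\|\varphi\|^2 .
\end{equation}
The first bound follows from independence. For the second, $\xi_1(\varphi)$ is the sum of three errors. Changing the number of centered points in each cell from $\lfloor\bar N\rfloor$ to $N_q$ has mean square $n^{-1}\sum_qE|N_q-\lfloor\bar N\rfloor|\Var_{P_q}\varphi\le C\bar N^{-1/2}\|\varphi\|^2$. Changing the length of the list has mean square $n^{-1}E|N'-n|\,\|\cA\varphi\|^2\le n^{-1/2}\|\varphi\|^2$. The quantile errors are independent and centered, and contribute at most $C\bar N^{-1}\|\varphi\|^2$. This proves \eqref{cov}, and with it the second part of (iii).

Let $S$ be the convolution with a smooth radial probability density rescaled to radius $\rho_0=\tau^{-3}n^{-1/2}$. Writing $\Pi=\Pi_{s_*}$, set
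$$G_*=(I-\Pi)\cG S\big(\xi_0+\cA(I-\Pi)\WN\big).$$
The independence and the invariances in (i) are clear. The Fourier coefficients of the expression in parentheses have bounded second moments, so $E\|G_*\|^2\le C\log(1/(\rho_0K(s_*)))\le C\ell$.

The kernel of $\cG$ is $O(|x|^{-1})$ with gradient $O(|x|^{-2})$. Hence
$$\|\cG\xi-\cG S\xi\|_{L^1}\le C\sqrt n\,\rho_0\log(1/\rho_0)\le C\tau^{-2}.$$
Next,
$$\cG S\xi-G=\cG S\xi_1+\Pi\cG S\xi_0+\Pi\cG(S\cA-I)\WN+(I-\Pi)\cG S(\cA-I)\Pi\WN .$$
By \eqref{cov}, the first term has mean square norm at most $C\tau\bar N^{-1/2}$. By \eqref{cov} and the inequality $\|\varphi-\cA\varphi\|+\|\varphi-S\varphi\|\le C\rho\|\nabla\varphi\|$, each of the other three has mean square norm at most $C\rho^2K(s_*)^2$. All four are negligible, which proves (iii).

Given $\cF_s$, the field $G$ is a function of the Gaussian coordinates of $(I-\Pi_s)\WN$ and of the points $X_{q,i}/\rho$, $i\le\bar N$, which are uniform in unit squares. This product law satisfies a Poincar\'e inequality with a universal constant. The function is $C/K(s)$-Lipschitz in the Gaussian coordinates. Moving one point by $\rho y$ within its cell changes $S\xi_0$ by the divergence of a field of norm at most $Cn^{-1/2}\rho|y|/\rho_0$, supported within distance $\rho_0$ of the cell. At most $C\bar N$ of these fields overlap. So the Lipschitz constant in the points is at most
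$$Cn^{-1/2}\sqrt{\bar N}\rho/\rho_0\le n^{-1/4}=1/K(\tau/2).$$
This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{square}]
The Neumann Green function of the square is the sum of the Green functions of $\R^2/2\Z^2$ with poles at $(\pm y_1,\pm y_2)$. In the kernel $J$ the singularities at $x=y$ cancel. What remains is a smooth function plus finitely many terms $\pm(x-y')/(2\pi|x-y'|^2)$, where $y'$ is a reflection or a translate of $y$ lying outside the open square. With $d(x)=\operatorname{dist}(x,\partial\Omega)$, it follows that
$$|J(x,y)|\le\frac C{d(x)+d_{\T^2}(x,y)},\qquad|\nabla_{x,y}J(x,y)|\le\frac C{d(x)^2}.$$
This gives the first assertion and shows that $J\in L^{5/2}(\Omega\times\Omega)$.

Extend $J$ periodically, and let $z\in\R^4$ be small. On the set where $x$ or $y$ is within $|z|^{1/3}$ of $\partial\Omega$ we use H\"older's inequality, and elsewhere we use the gradient bound. We get
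$$\|J(\cdot+z)-J\|^2_{L^2}\le C(|z|^{1/15}+|z|^{2/3}).$$
The Fourier tails beyond $K(s)$ and the error of cell averaging are bounded by a constant times this modulus of continuity at the scales $1/K(s)$ and $\rho$, respectively.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{trunc}]
By approximation and weak compactness we may assume that $\zeta+\sigma=\nabla\varphi$ with $\varphi$ smooth on $\R^2$. Let $\alpha=\tau^{-3}$ and $F=(|\nabla\varphi|-1)_+$. Let $\Sigma$ be the periodic set where the Hardy--Littlewood maximal function of $F$ is at most $\alpha^2$. By the maximal theorem, its complement has measure at most $C\alpha^{-4}\|F\|^2$ per period.

For $x,y\in\Sigma$, consider the paths made of two segments that meet on the perpendicular bisector, within distance $\alpha|x-y|$ of the midpoint. Their lengths are at most $(1+2\alpha)|x-y|$. The average over these paths of the line integral of $F$ is at most
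$$\frac C\alpha\sum_{p\in\{x,y\}}\int_{|z-p|\le|x-y|}\frac{F(z)}{|z-p|}\,dz\le C\alpha|x-y|,$$
as one sees by summing over dyadic annuli. So $\varphi$ is $(1+C\alpha)$-Lipschitz on $\Sigma$. Define
$$\varphi'(x)=\inf_{y\in\Sigma}\{\varphi(y)+(1+C\alpha)|x-y|\},$$
or $\varphi'(x)=\zeta\cdot x$ if $\Sigma$ is empty. Then $\varphi'(x)-\zeta\cdot x$ is periodic, and its gradient $\sigma'$ equals $\sigma$ almost everywhere on $\Sigma$. Therefore
$$\|\sigma-\sigma'\|^2\le C\alpha^{-4}\|F\|^2\le C\tau^{-4}\int g(\zeta+\sigma),$$
and Young's inequality concludes. On the square, first extend the potential by even reflections to a function of period two.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{profile}]
In the radial variable $r$, with $p=-u'$, the equation reads $pp'=4r/u^2$ with $p(0)=0$. Writing $u(r)=\tilde u(r^2)$, it becomes
$$\tilde u'(x)=-\Big(\int_0^1\tilde u(xy)^{-2}dy\Big)^{1/2}.$$
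For each $\tilde u(0)>0$, the contraction principle gives a unique solution near zero. Applied on a complex disc, it shows that the solution is analytic. The solution continues as long as $u>0$. Since $p$ increases, $u$ reaches zero at a finite radius. The equation is invariant under $u\mapsto u(\lambda\,\cdot)/\lambda$, so exactly one initial value makes this radius equal to one.

From $(p^3)'=12r(1/u)'$ we see that $p$ has order $u^{-1/3}$ near $r=1$. Then $p'=4r/(pu^2)$ has order $u^{-5/3}$, and one more differentiation gives $|p''|\le Cu^{-3}$. The eigenvalues of $-D^2u$ are $p'$ and $p/r$, and they are positive on the open disc. This proves the bounds for $u$.

The map $-\nabla u$ is a diffeomorphism from the open disc onto $\R^2$, with inverse $\nabla\Lambda$. The first three radial derivatives of $\Lambda$ at radius $p(r)$ are $r$, $1/p'$ and $-p''/(p')^3$. All are bounded, which gives the assertions on $\Lambda$.
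\end{proof}

\begin{proof}[Proof of Lemma~\ref{patch}]
Both functions are convex, being partial minima of jointly convex functionals. Their rotation invariance follows from Lemma~\ref{coupling}(i). Write the unique minimizers as
$$B_a=\nabla^\perp\psi_a,\qquad\sigma_a=\kappa\Gamma_{s,s+\ell}+\nabla\varphi_a,$$
with potentials of mean zero. Compare with $\psi=\varphi=0$, and use $f\ge\nu|\cdot|^2$ and $g\ge\frac\mu2|\cdot|^2$. This shows that $U_s$ and $D_{s,\kappa}$ are moderate, and that
\begin{equation}\label{apriori}
\nu E\|B_a\|^2+E\|\sigma_a\|^2\le\tau^C(1+|a|^2),\qquad E\|\psi_a\|^2+E\|\varphi_a\|^2\le\frac{\tau^C(1+|a|^2)}{\nu K(s+\ell)^2}.
\end{equation}
By uniqueness, the joint law of $(G^s,\psi_a,\varphi_a)$ is invariant under translations by $\rho\Z^2$.

Let $N$ be the power of two in $[K(s+\ell/2),2K(s+\ell/2))$, so that $N^{-1}\Z^2\subset\rho\Z^2$. Fix a nonnegative Schwartz function $\chi$ with integral one and Fourier transform supported in the open unit disc. For $z\in N^{-1}\Z^2/\Z^2$, let $\chi_z$ be the periodization of $\chi(N(\cdot-z))$. It has only modes $|k|<N$. Moreover $\sum_z\chi_z=1$, by Poisson summation, and $\sum_z|\nabla\chi_z|\le CN$.

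Given $v$, let $v_z=N^2\int\chi_zv$. The kernel $N^2\sum_z\chi_z(x)\chi_z(y)$ has unit mass and decays rapidly at the scale $1/N$. Splitting $v$ into $\Pi_sv$ and the remainder, we deduce that
\begin{equation}\label{osc}
\sum_z\int\chi_z|v-v_z|^2\le C\frac{K(s)^2}{N^2}\|v\|^2+C\|v-\Pi_sv\|^2 .
\end{equation}
As competitors in \eqref{Pb} and \eqref{Db} we take
$$B=\nabla^\perp\sum_z\chi_z\psi_{v_z},\qquad\sigma=\kappa\Gamma_{s,s+\ell}+\nabla\sum_z\chi_z\varphi_{v_z}.$$
They belong to $\cB_s$ and $\cS_s$, since $K(s+\ell)-N>K(s)$.

For a function $F\ge0$ with periods $N^{-1}\Z^2$ we have $\int|\nabla\chi_z|F\le CN^{-1}\int F$. Apply this to $F=E\psi_{v_z}^2$. By Cauchy--Schwarz and \eqref{apriori},
$$E\Big\|\sum_z\psi_{v_z}\nabla\chi_z\Big\|^2\le C\sum_zE\|\psi_{v_z}\|^2\le\nu^{10}(1+\|v\|^2),$$
and the same holds for $\varphi_{v_z}$. Together with \eqref{osc}, this shows that each of the fields
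$$v+B-\sum_z\chi_z(v_z+B_{v_z}),\qquad v+\sigma-\sum_z\chi_z(v_z+\sigma_{v_z}),\qquad\sigma-\sum_z\chi_z\sigma_{v_z}$$
has mean square norm at most $\beta^2:=C\nu^{10}(1+\|v\|^2)+C\|v-\Pi_sv\|^2$.

The local Lipschitz constants of $f$ and $g$ at $y$ are at most $1+2\nu|y|$ and $2|y|/\mu$. By \eqref{apriori}, replacing $v+B$, $v+\sigma$ and $\sigma$ by these convex combinations therefore changes the expected energies by at most $\tau^C(1+\|v\|)\beta\le R_s(v)$. After this replacement, convexity bounds the primal energy by
$$\sum_z\int\chi_z\,Ef(v_z+G^s+B_{v_z})=N^{-2}\sum_zU_s(v_z)\le\int U_s(v).$$
The equality holds because the expected energy density has periods $N^{-1}\Z^2$, and the inequality is Jensen's. The same computation with the density $g(v_z+\sigma_{v_z})-\sigma_{v_z}\cdot G^s$ bounds the dual energy by $\int D_{s,\kappa}(v)$.
\end{proof}

\end{document}
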